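\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\def\R{{\mathbb R}}
\def\cS{{\mathcal S}}
\def\cE{{\mathcal E}}
\def\cC{{\mathcal C}}
\def\cH{{\mathcal H}}
\def\one{{\mathbf 1}}
\def\p{\partial}
\def\D{\Delta}
\def\e{\varepsilon}
\def\pf{\medskip\noindent{\sl Proof}. }

\begin{document}

\title[Hardy-Rellich identities and uniqueness]{Hardy-Rellich identities and uniqueness of positive solutions to Hamiltonian elliptic systems of any order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that the Schr\"odinger system $-\D u+u=v^q$, $-\D v+v=u^p$ in $\R^n$ has, up to translations, exactly one positive solution vanishing at infinity, for all $n\ge1$ and all $p,q\ge1$, $pq>1$ below the critical hyperbola. This solution is nondegenerate. The same holds when $-\D+1$ is replaced by any product $\prod_{j=1}^m(-\D+a_j)$ with $a_j>0$. In particular, Kwong's theorem extends to the fourth order equation with mixed dispersion in the whole cooperative range, and to $(1-\D)^mu=u^p$ for every integer $m\ge 1$. The main step is a sharp Hardy-Rellich inequality whose weights are given by the solution itself, which we derive from identities with signed remainders.
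\end{abstract}

\maketitle
\noindent{\small{\bf 2020 MSC:} {\sl 35A02, 35J47, 35J30, 35A23}}

\noindent{\small{\bf Keywords:} {\sl Hamiltonian systems, uniqueness, nondegeneracy, Hardy-Rellich identities}}

\section{Introduction}
A basic result on semilinear elliptic equations, proved by Kwong \cite{K} after the works of Coffman \cite{C} and McLeod-Serrin \cite{MS}, states that for subcritical $p>1$ the problem
\begin{align}\label{NLS}
-\D u+u=u^p,\quad u>0\ \mbox{ in }\R^n,\quad u(x)\to0\ \mbox{ as }|x|\to\infty
\end{align}
has only one solution up to translations. Together with the nondegeneracy of this solution, it underlies much of the theory of concentration phenomena and of the stability of solitary waves.

\medskip
The Hamiltonian counterpart of \eqref{NLS} is the system
\begin{align}\label{HS}
-\D u+u=v^q,\quad -\D v+v=u^p\quad\mbox{in }\R^n.
\end{align}
Existence, decay and radial symmetry of its positive solutions were obtained by de Figueiredo-Yang \cite{FY}, Sirakov \cite{S}, Busca-Sirakov \cite{BS} and Bonheure-dos Santos-Ramos \cite{BSR}; we refer to the survey \cite{BST}. Uniqueness is a long-standing question. When $p=q$, one has $u=v$ and Kwong's theorem applies. Without the linear terms and in a ball, uniqueness follows from scaling, see Dalmasso \cite{D}. Neither reduction is available for \eqref{HS} with $p\ne q$, and shooting involves two initial values.

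\smallskip
The same difficulty occurs for scalar equations of higher order, such as the equation with mixed dispersion
\begin{align}\label{MD}
\gamma\D^2u-\beta\D u+\alpha u=u^p\quad\mbox{in }\R^n,\qquad \alpha,\gamma>0,\quad\beta\ge2\sqrt{\alpha\gamma}.
\end{align}
Here the uniqueness results that we know concern $n=1$, going back to Amick-Toland \cite{AT}, or least energy solutions with small $\gamma$, see Bonheure-Nascimento \cite{BN} and Bonheure-Casteras-dos Santos-Nascimento \cite{BCSN}. For $(1-\D)^mu=u^p$, the radial symmetry is due to Ma-Chen \cite{MC}. For the related theory of Morse index one solutions with the fractional Laplacian, see Frank-Lenzmann-Silvestre \cite{FLS} and Fall-Weth \cite{FW}.

\medskip
This leads to the following question: Does Kwong's theorem hold for \eqref{HS}, for \eqref{MD}, and at every order?

\smallskip
As far as we know, the answer was not known for any of these problems. We treat them together. Let $a_1,\dots,a_m>0$ and
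$$P=L_1L_2\cdots L_m,\qquad L_j=-\D+a_j.$$
Denoting by $C_0(\R^n)$ the space of continuous functions vanishing at infinity, we consider, in the sense of distributions,
\begin{align}\label{sys}
Pu=v^q,\quad Pv=u^p,\quad u,v>0\ \mbox{ in }\R^n,\qquad u,v\in C_0(\R^n).
\end{align}
Throughout the paper, $n,m\ge1$ are integers, $p,q\ge1$ and $pq>1$.

\begin{thm}\label{thm1}
The system \eqref{sys} has a solution if and only if
\begin{align}\label{sub}
\frac n{p+1}+\frac n{q+1}>n-2m.
\end{align}
In that case, the solution $(u,v)$ is unique up to translations. It is also nondegenerate: if $\phi,\psi\in L^2(\R^n)$ satisfy
\begin{align}\label{lin}
P\phi=qv^{q-1}\psi,\qquad P\psi=pu^{p-1}\phi,
\end{align}
then $(\phi,\psi)=(e\cdot\nabla u,e\cdot\nabla v)$ for some $e\in\R^n$.
\end{thm}

The new assertions are uniqueness and nondegeneracy, for which nothing is assumed about the energy or the Morse index. The case $m=1$ is \eqref{HS}. Taking $p=q$, we get a scalar result, which covers \eqref{MD} when $m=2$.

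\begin{cor}\label{cor1}
Let $p>1$ and $(n-2m)p<n+2m$. Up to translations, the equation $Pu=u^p$ has exactly one positive solution $u\in C_0(\R^n)$, and the kernel of $P-pu^{p-1}$ in $L^2(\R^n)$ is spanned by $\p_1u,\dots,\p_nu$. Moreover, every real extremal of the sharp Sobolev inequality
\begin{align}\label{Sob}
\|P^{1/2}w\|_2^2\ge C_*\|w\|_{p+1}^2,\quad\forall\;w\in H^m(\R^n),
\end{align}
is a multiple of a translate of $u$.
\end{cor}

Proposition \ref{propHR} adapts an identity of Huang-Ye \cite{HY}, who derive higher order Hardy-Rellich inequalities from equalities. They iterate the formula
\begin{align}\label{HYid}
\int V|\D\psi|^2=\int\frac{\D(V\D f)}f\psi^2-2\int Vf\D f\,\Big|\nabla\frac\psi f\Big|^2+\int V\Big|\D\psi-\frac{\D f}f\psi\Big|^2,
\end{align}
and so express all the remainders through the successive quotients $\D^\ell\psi/\D^\ell f$. We run this scheme with the factors of $P$, the weight $V=u^{1-p}$ and $f=v$. It gives $\int u^{1-p}|P\psi|^2\ge\int v^{q-1}\psi^2$, with equality for $\psi=v$. Theorem \ref{thm1} rests on the value of the next constant.

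\begin{thm}\label{thm2}
Let $(u,v)$ be any solution of \eqref{sys}. If $\psi\in H^{2m}(\R^n)$ and $\int_{\R^n}v^q\psi\,dx=0$, then
\begin{align}\label{gap}
\int_{\R^n}\frac{|P\psi|^2}{u^{p-1}}dx\ge pq\int_{\R^n}v^{q-1}\psi^2dx.
\end{align}
Equality holds exactly when $\psi=e\cdot\nabla v$ with $e\in\R^n$.
\end{thm}

The difficult case is that of radial $\psi$. We first observe that each step of the iteration preserves the monotonicity of the quotient, so that the radial problem has an optimizer with $\psi/v$ monotone. We test this optimizer against the dilations of $(u,v)$. The lack of scale invariance produces lower order terms with no apparent sign. However, they are given by a positive convolution operator which commutes with $P$, and this turns them into polarized Hardy remainders of pairs of monotone functions. The outcome is the identity \eqref{key}, where every term has a sign. Finally, Theorem \ref{thm2} shows that every solution attracts a normalized iteration on a connected set, which leaves room for only one solution.

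\smallskip
Several ingredients are classical. Preservation of monotone quotients is a form of total positivity, see Karlin \cite{Ka}; total positivity was applied to one-dimensional solitary waves by Albert \cite{A}. Testing a second eigenfunction against dilations is the usual route to nondegeneracy when the Morse index is one, see \cite{FLS}. Remainders written as double integrals are ground state representations, as in Frank-Lieb-Seiringer \cite{FLiS}. The normalized iteration is Boyd's nonlinear power method \cite{B}, and is close to Petviashvili's scheme, see \cite{PS}.

\medskip
Section 2 collects the basic properties of solutions. The iterated identity is established in section 3, and Theorem \ref{thm2} in section 4. In section 5, we apply them to prove Theorem \ref{thm1} and Corollary \ref{cor1}.

\section{Preliminaries}
Unless otherwise indicated, integrals are taken over $\R^n$ with respect to the Lebesgue measure, and $r=|x|$. We use the same letter for a kernel and for the corresponding convolution operator. If $h_t$ is the heat kernel, the inverses of $L_j$ and $P$ on tempered distributions are
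$$G_j=\int_0^\infty e^{-a_jt}h_t\,dt,\qquad K=G_1*\cdots*G_m=\int_0^\infty k(t)h_t\,dt,$$
where $0<k(t)\le t^{m-1}e^{-t\min_j a_j}$. These formulas imply the following facts.
\begin{itemize}
\item[(K1)] $G_j$ and $K$ are positive, radial and strictly decreasing in $r$.
\item[(K2)] For small $\delta>0$, the functions $G_j$, $K$ and their gradients belong to $L^1(e^{\delta r}dx)$.
\item[(K3)] If $0\le\theta<\min(1,2m/n)$, then $K\in L^{1/(1-\theta)}$. Hence $K$ is bounded from $L^s$ to $L^t$ whenever $1\le s\le t\le\infty$ and $1/s-1/t=\theta$.
\end{itemize}
In particular, the equations in \eqref{sys} are equivalent to
\begin{align}\label{int}
u=K(v^q),\qquad v=K(u^p).
\end{align}
Let $\Sigma$ be an open half-space and $y\mapsto y^*$ the reflection across $\p\Sigma$. If $f$ is odd under this reflection, then for $x\in\Sigma$,
\begin{align}\label{odd}
Kf(x)=\int_\Sigma K_\Sigma(x,y)f(y)\,dy,\qquad K_\Sigma(x,y):=K(x-y)-K(x-y^*).
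\end{align}
The kernel $K_\Sigma$ is symmetric, and $0<K_\Sigma(x,y)\le K(x-y)$ on $\Sigma\times\Sigma$ by (K1).

\smallskip
The next lemma is of a standard type, see \cite{BS,CLO,MC}. We include the proof in order to cover all our exponents and operators.

\begin{lem}\label{lemsym}
Let $(u,v)$ solve \eqref{sys}. Then $u,v$ are smooth, and $u,v,\nabla u,\nabla v$ decay exponentially. After a translation, $u$ and $v$ are radial, with $u'(r)<0$ and $v'(r)<0$ for $r>0$.
\end{lem}

\pf Smoothness follows from elliptic regularity and positivity. Exchanging $u$ and $v$ if necessary, we may assume in this proof that $p>1$. Put $H=\|v\|_\infty^{q-1}K*K$, and fix $\delta>0$ with $M:=\int He^{\delta r}<\infty$. Choose $R$ such that $u^{p-1}\le\e:=1/(2M)$ outside $B_R$. By \eqref{int},
$$u\le H(u^p)\le H(u^p\one_{B_R})+\e Hu.$$
Since $u$ is bounded, iteration gives $u\le\sum_{i\ge0}\e^iH^{i+1}(u^p\one_{B_R})$. As $H(e^{-\delta r})\le Me^{-\delta r}$, we obtain $u\le Ce^{-\delta r}$. The decay of $v$ and of the gradients follows from \eqref{int} and (K2).

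\smallskip
Fix a unit vector $e$ and let $\Sigma_\lambda=\{x\cdot e>\lambda\}$. On $\Sigma_\lambda$, set $U=u(x)-u(x^*)$, $V=v(x)-v(x^*)$ and $E_\lambda=\{x\in\Sigma_\lambda:U>0\}$. Extend $U^+$ and $V^+$ by zero. By \eqref{odd} and the convexity of the powers,
$$V^+\le pK(u^{p-1}U^+),\qquad U^+\le qK(v^{q-1}V^+).$$
By (K3), $H\in L^s$ for some $1<s<\infty$. Denoting by $s'$ the conjugate exponent, we get
$$\|U^+\|_\infty\le pq\|H\|_s\|u^{p-1}\one_{E_\lambda}\|_{s'}\|U^+\|_\infty.$$
Hence $E_\lambda$ is empty as soon as $\|u^{p-1}\one_{E_\lambda}\|_{s'}$ is small enough, in particular for large $\lambda$. Let $\lambda_0$ be the infimum of the numbers $\lambda$ such that $E_{\lambda'}=\emptyset$ for all $\lambda'\ge\lambda$. It is finite because $u$ is positive and vanishes at infinity, and $U\le0$ for $\lambda=\lambda_0$.

Suppose that $U\not\equiv0$ for $\lambda=\lambda_0$. Then \eqref{odd} gives $V<0$, and then $U<0$, in $\Sigma_{\lambda_0}$. Thus $\one_{E_\lambda}\to0$ a.e.\ as $\lambda\to\lambda_0$. By dominated convergence, $E_\lambda$ is empty for all $\lambda$ near $\lambda_0$, a contradiction. So $u$ is symmetric with respect to $\p\Sigma_{\lambda_0}$.

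This hyperplane contains the barycenter of $u$, which we take as origin. Since $e$ is arbitrary, $u$ is radial and nonincreasing, and $v=K(u^p)$ is radial. Finally, writing $\p_e=e\cdot\nabla$, we have
\begin{align}\label{trans}
\p_ev=pK(u^{p-1}\p_eu),\qquad\p_eu=qK(v^{q-1}\p_ev).
\end{align}
By \eqref{odd}, we conclude that $\p_ev<0$ and $\p_eu<0$ in $\Sigma_0$. \qed

\medskip
From now on, solutions are centered at the origin. Denote
$$D=x\cdot\nabla,\qquad J=2\sum_{j=1}^ma_jG_j.$$
The kernel $J$ is positive, even and integrable.

\begin{lem}\label{lemdil}
Every solution of \eqref{sys} satisfies
\begin{align}\label{dil}
Du=qK(v^{q-1}Dv)+2mu-Ju,\qquad Dv=pK(u^{p-1}Du)+2mv-Jv.
\end{align}
Consequently, \eqref{sub} is necessary for the existence of a solution.
\end{lem}

\pf We have $L_jD=DL_j+2(L_j-a_j)$, hence $PD=DP+(2m-J)P$. Applying this to $u$ and $v$, and inverting $P$, we get \eqref{dil}. By \eqref{int}, $I:=\int u^{p+1}=\int v^{q+1}$. Multiplying the first equality in \eqref{dil} by $u^p$ and integrating, we find
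$$-\frac n{p+1}I=-\frac{nq}{q+1}I+2mI-\int u^pJu.$$
The last integral is positive, which gives \eqref{sub}. \qed

\section{Hardy-Rellich identity associated with a solution}
In this section and the next one, $(u,v)$ is a fixed solution of \eqref{sys}. Let
$$d\mu=u^{p+1}dx,\qquad d\nu=v^{q+1}dx,$$
and denote by $\|\cdot\|_\mu$, $\|\cdot\|_\nu$ the corresponding $L^2$ norms. Define $\cS:L^2(\mu)\to L^2(\nu)$ and its adjoint by
\begin{align}\label{defS}
\cS\eta=\frac{K(u^p\eta)}v,\qquad\cS^*\xi=\frac{K(v^q\xi)}u.
\end{align}
The operator $\cS$ is unitarily equivalent to $v^{(q-1)/2}Ku^{(p-1)/2}$ acting on $L^2(\R^n)$, so it is bounded and injective. It is compact, because the Fourier transform of $K$ and at least one of the two bounded weights vanish at infinity. Both $\cS$ and $\cS^*$ commute with the action of $O(n)$. Moreover, $\cS1=1$ and $\cS^*1=1$, so both operators preserve the property of having mean zero.

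\smallskip
We factorize $\cS$ by setting, for $1\le j\le m$,
$$f_0=u^p,\quad f_j=G_jf_{j-1},\qquad g_m=v^q,\quad g_{j-1}=G_jg_j.$$
Then $f_m=v$ and $g_0=u$. All these functions are smooth, positive and radial, and they decay exponentially together with their gradients. For $\eta\in L^\infty(\R^n)$, define
$$\eta_0=\eta,\qquad\eta_j=\frac{G_j(f_{j-1}\eta_{j-1})}{f_j},\quad1\le j\le m.$$
Thus $\eta_m=\cS\eta$. If $\psi=K(u^p\eta)$, then $\eta_j$ is the quotient of $L_{j+1}\cdots L_m\psi$ by $L_{j+1}\cdots L_mv$. For $j\ge1$, we have $|\eta_j|\le\|\eta\|_\infty$ and $\eta_j\in W^{2,s}_{loc}$ for all $s<\infty$. The equations $L_j(f_j\eta_j)=f_{j-1}\eta_{j-1}$ and $L_jf_j=f_{j-1}$ yield
\begin{align}\label{step}
{\rm div}\big(f_j^2\nabla\eta_j\big)=f_jf_{j-1}(\eta_j-\eta_{j-1}).
\end{align}

The following is the identity of \cite[Theorem 1.3]{HY}, adapted to $P$.

\begin{prop}\label{propHR}
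For any $\eta\in L^\infty(\R^n)$, there holds
\begin{align}\label{HR}
\|\eta\|_\mu^2-\|\cS\eta\|_\nu^2=\sum_{j=1}^m\int g_{j-1}\Big[2f_j|\nabla\eta_j|^2+f_{j-1}(\eta_j-\eta_{j-1})^2\Big].
\end{align}
Consequently, $\|\cS\eta\|_\nu<\|\eta\|_\mu$ for every nonconstant $\eta\in L^2(\mu)$.
\end{prop}

\pf By \eqref{step},
$$L_j(f_j\eta_j^2)=f_{j-1}\eta_{j-1}^2-f_{j-1}(\eta_j-\eta_{j-1})^2-2f_j|\nabla\eta_j|^2.$$
Multiply by $g_{j-1}\chi(x/R)$, where $\chi$ is a radial nonincreasing cut-off function equal to $1$ near the origin. Move $L_j$ onto this factor and let $R\to\infty$, using monotone convergence for the gradient term and dominated convergence for the others. Since $L_jg_{j-1}=g_j$, the $j$-th term of the sum in \eqref{HR} equals
$$\int f_{j-1}g_{j-1}\eta_{j-1}^2-\int f_jg_j\eta_j^2.$$
Summation over $j$ gives \eqref{HR}, and $\|\cS\|\le1$ follows by density.

Suppose that $\|\cS\eta\|_\nu=\|\eta\|_\mu$, and take bounded functions $\eta^{(i)}\to\eta$ in $L^2(\mu)$. The term $j=1$ of \eqref{HR} shows that $\eta^{(i)}_1\to\eta$ in $L^2(\mu)$ and $\nabla\eta_1^{(i)}\to0$ in $L^2_{loc}$. Hence $\eta$ is constant. \qed

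\medskip
The same iteration carries monotonicity from each quotient to the next one.

\begin{lem}\label{lemmon}
If $\eta\in L^2(\mu)$ is radial and nonincreasing, then so is $\cS\eta$. The same is true for $\cS^*$.
\end{lem}

\pf By truncation, we may assume that $\eta$ is bounded. Suppose that $\eta_{j-1}$ is nonincreasing, and let
$$\Phi(r)=r^{n-1}f_j^2\eta_j'=r^{n-1}\big[f_j(f_j\eta_j)'-f_j'f_j\eta_j\big].$$
This function is locally absolutely continuous on $(0,\infty)$. It tends to $0$ as $r\to0$ because $\eta_j$ is radial and $C^1$, and as $r\to\infty$ by exponential decay. By \eqref{step},
$$\Phi'=r^{n-1}f_jf_{j-1}(\eta_j-\eta_{j-1}).$$
Assume that $\Phi(r_0)>0$, and let $(r_1,r_2)$ be the component of $\{\Phi>0\}$ containing $r_0$. Then $\Phi$ tends to zero at both ends of this interval, and $\eta_j-\eta_{j-1}$ is increasing on it. Therefore $\Phi'\le0$ on $(r_1,r_0)$ or $\Phi'\ge0$ on $(r_0,r_2)$. Either case gives $\Phi(r_0)\le0$, which is absurd.

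So $\eta_j$ is nonincreasing, and we conclude by induction on $j$. Exchanging $(u,p)$ and $(v,q)$ gives the claim for $\cS^*$. \qed

\section{The second best constant}
Here we locate the top of the spectrum of $\cS^*\cS$, and deduce Theorem \ref{thm2}.

\subsection{Radial functions}
Let $\cH$ be the space of radial functions in $L^2(\mu)$ with mean zero, and let $\kappa$ be the norm of the restriction of $\cS$ to $\cH$. Since $\cS$ is injective and compact, Proposition \ref{propHR} gives $0<\kappa<1$.

\begin{prop}\label{proprad}
There holds $pq\kappa^2<1$.
\end{prop}

\pf {\sl Step 1. A monotone optimizer.} The nonincreasing functions $\one_{B_R}-\mu(B_R)/\mu(\R^n)$, $R>0$, span a dense subspace of $\cH$. Hence one of them, say $\zeta$, has a nonzero projection $\eta$ onto the eigenspace of $\cS^*\cS|_\cH$ for the eigenvalue $\kappa^2$. By the spectral theorem, $\kappa^{-2i}(\cS^*\cS)^i\zeta\to\eta$ as $i\to\infty$. Lemma \ref{lemmon} shows that $\eta$ and $\xi:=\kappa^{-1}\cS\eta$ are nonincreasing. They are nonconstant, and
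\begin{align}\label{pair}
K(u^p\eta)=\kappa v\xi,\qquad K(v^q\xi)=\kappa u\eta,\qquad\int\eta\,d\mu=\int\xi\,d\nu=0.
\end{align}
Since $p,q\ge1$, the functions $u^p\eta$ and $v^q\xi$ belong to $L^2(\R^n)$. By \eqref{pair}, so do $u\eta$ and $v\xi$. This ensures the absolute convergence of all the integrals below.

\smallskip
{\sl Step 2. Testing against dilations.} Set
$$A=\int u^p\eta\,Du,\quad B=\int v^q\xi\,Dv,\quad \alpha=-\int u^p\eta\,Ju,\quad\beta=-\int v^q\xi\,Jv.$$
Multiply the two equalities in \eqref{dil} by $u^p\eta$ and $v^q\xi$ respectively, and integrate. Using \eqref{pair}, we get $A=q\kappa B+\alpha$ and $B=p\kappa A+\beta$. Hence
\begin{align}\label{AB}
(1-pq\kappa^2)A=\alpha+q\kappa\beta.
\end{align}

We claim that $A>0$. Let $F={\rm div}(xu^{p+1})=nu^{p+1}+(p+1)u^pDu$. The divergence theorem gives $\int F=0$ and $\int_{B_R}F>0$ for every $R>0$. As $\eta$ has mean zero, the layer cake formula yields
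$$(p+1)A=\int\eta F=\int_0^\infty\int_{\{\eta>t\}}F\,dx\,dt-\int_{-\infty}^0\int_{\{\eta\le t\}}F\,dx\,dt=\int_\R\int_{\{\eta>t\}}F\,dx\,dt.$$
Up to a null set, $\{\eta>t\}$ is empty, the whole space, or a ball centered at the origin. The last case occurs for an interval of values of $t$, since $\eta$ is not constant. The claim follows.

\smallskip
{\sl Step 3. The sign of the lower order terms.} Consider the polarized Hardy remainders
\begin{align*}
\cE_u&=\frac12\iint J(x-y)u(x)u(y)\big[u^{p-1}(x)-u^{p-1}(y)\big]\big[\eta(x)-\eta(y)\big]\,dx\,dy,\\
\cE_v&=\frac12\iint J(x-y)v(x)v(y)\big[v^{q-1}(x)-v^{q-1}(y)\big]\big[\xi(x)-\xi(y)\big]\,dx\,dy.
\end{align*}
The four functions in the brackets are radial and nonincreasing, so $\cE_u,\cE_v\ge0$. Moreover, $u$ and $v$ are strictly decreasing and $\max(p,q)>1$, so at least one remainder is positive. Expanding the product, we have
$$\cE_u=\int u^p\eta\,Ju-\int u\eta\,J(u^p).$$
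On the other hand, $J$ and $K$ commute. Thus \eqref{int} and \eqref{pair} give
$$\beta=-\int v^q\xi\,KJ(u^p)=-\kappa\int u\eta\,J(u^p).$$
Therefore $\beta=\kappa(\alpha+\cE_u)$ and, in the same way, $\alpha=\kappa(\beta+\cE_v)$. Solving for $\alpha$ and $\beta$, we get
$$(1-\kappa^2)\alpha=\kappa^2\cE_u+\kappa\cE_v,\qquad(1-\kappa^2)\beta=\kappa\cE_u+\kappa^2\cE_v.$$
Substitution in \eqref{AB} gives the identity
\begin{align}\label{key}
(1-\kappa^2)(1-pq\kappa^2)A=(1+q)\kappa^2\,\cE_u+\kappa(1+q\kappa^2)\,\cE_v.
\end{align}
The right-hand side is positive, $A>0$ and $\kappa<1$. Hence $pq\kappa^2<1$. \qed

\begin{rem}
If $q<1<p$, then $\cE_v$ is negative and \eqref{key} no longer decides the sign of $1-pq\kappa^2$. We make no claim in that case.
\end{rem}

\subsection{Odd functions}
Fix a unit vector $e$, let $\Sigma=\{x\cdot e>0\}$, and put
$$\eta_e=-\sqrt p\,\frac{\p_eu}u\in L^2(\mu),\qquad\xi_e=-\sqrt q\,\frac{\p_ev}v\in L^2(\nu).$$
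These functions are odd under the reflection across $\p\Sigma$ and positive in $\Sigma$. By \eqref{trans},
\begin{align}\label{Se}
\sqrt{pq}\,\cS\eta_e=\xi_e,\qquad\sqrt{pq}\,\cS^*\xi_e=\eta_e.
\end{align}

\begin{lem}\label{lemodd}
If $\eta\in L^2(\mu)$ is odd under the reflection across $\p\Sigma$, then $pq\|\cS\eta\|_\nu^2\le\|\eta\|_\mu^2$. Equality holds only for multiples of $\eta_e$.
\end{lem}

\pf Let $\xi=\sqrt{pq}\,\cS\eta$, which is also odd. Consider
$$\mathcal R=\int_\Sigma\int_\Sigma K_\Sigma(x,y)\,(v^q\xi_e)(x)\,(u^p\eta_e)(y)\Big[\frac{\xi(x)}{\xi_e(x)}-\frac{\eta(y)}{\eta_e(y)}\Big]^2dx\,dy.$$
Expanding the square and using \eqref{odd} and \eqref{Se}, we obtain
$$2\mathcal R=\frac{\|\xi\|_\nu^2+\|\eta\|_\mu^2}{\sqrt{pq}}-2\int\xi\,\cS\eta\,d\nu=\frac{\|\eta\|_\mu^2-pq\|\cS\eta\|_\nu^2}{\sqrt{pq}}.$$
Clearly $\mathcal R\ge0$, and $\mathcal R=0$ forces $\eta/\eta_e$ to be constant. \qed

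\subsection{Proof of Theorem \ref{thm2}}
Let $Z=\{e\cdot\nabla u/u:e\in\R^n\}$. The compact nonnegative operator $\cS^*\cS$ equals the identity on the constants and, by \eqref{Se}, equals $1/(pq)$ on $Z$. We claim that
\begin{align}\label{spec}
\mbox{all the eigenvalues of $\cS^*\cS$ on $(\R\oplus Z)^\perp$ are smaller than $1/(pq)$.}
\end{align}
Indeed, let $\eta\in(\R\oplus Z)^\perp$ satisfy $\cS^*\cS\eta=\lambda\eta$ with $\lambda\ge1/(pq)$. For each unit vector $e$, the odd part of $\eta$ under the reflection across $\{x\cdot e=0\}$ solves the same equation. By Lemma \ref{lemodd}, it is a multiple of $\eta_e$. It is also orthogonal to $\eta_e$, so it vanishes. Since reflections generate $O(n)$, we have $\eta\in\cH$, and Proposition \ref{proprad} gives $\eta=0$.

\smallskip
Now take $\psi$ as in Theorem \ref{thm2}. We may assume that the left-hand side of \eqref{gap} is finite. Then $\eta=u^{-p}P\psi$ belongs to $L^2(\mu)$, and
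$$\cS\eta=\frac\psi v,\qquad\int\eta\,d\mu=\int v^q\psi=0.$$
So \eqref{gap} reads $\|\eta\|_\mu^2\ge pq\|\cS\eta\|_\nu^2$. By \eqref{spec}, this inequality is true, and it is an equality exactly when $\eta\in Z$. By \eqref{trans}, this means that $\psi=e\cdot\nabla v$ for some $e\in\R^n$. \qed

\section{Applications to uniqueness}
From now on, \eqref{sub} is assumed. It means that
$$0<\theta:=1-\frac1{p+1}-\frac1{q+1}<\min\Big(1,\frac{2m}n\Big).$$
By (K3), $K$ is bounded from $L^{(p+1)/p}$ to $L^{q+1}$, and from $L^{(q+1)/q}$ to $L^{p+1}$. For a sign-changing function $w$, we write $w^p=|w|^{p-1}w$, and likewise with $q$.

\subsection{A globally convergent iteration}
Define
$$T(w)=K\big[(Kw^p)^q\big],\qquad N(w)=\frac{T(w)}{\|T(w)\|_{p+1}},$$
where $Kw^p$ stands for $K(w^p)$. Since $p,q\ge1$, the map $T$ is of class $C^1$ on $L^{p+1}(\R^n)$. It is positively homogeneous of degree $pq$, and $N$ is $C^1$ where $T\ne0$.

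\begin{lem}\label{lemreg}
If $u\in L^{p+1}$ is nonnegative and nonzero, and $T(u)=u$, then $u$ and $v=K(u^p)$ solve \eqref{sys}.
\end{lem}

\pf Fix $\e>0$ with $\theta+\e<\min(1,2m/n)$. For $\tau\in[0,1]$ and $\tau'=\max(\tau-\e,0)$,
$$0\le\frac{p\tau}{p+1}-\frac{\tau'}{q+1}=\tau\theta+\frac{\tau-\tau'}{q+1}\le\theta+\e.$$
Thus, by (K3), $u\in L^{(p+1)/\tau}$ implies $v\in L^{(q+1)/\tau'}$. The same holds with $(u,p)$ and $(v,q)$ exchanged. Starting from $\tau=1$, we get $u,v\in L^\infty$ after finitely many steps. By \eqref{int}, both functions are then positive and uniformly continuous. As $u\in L^{p+1}$ and $v\in L^{q+1}$, they vanish at infinity. \qed

\medskip
Let $\cC$ be the set of nonnegative, radial, nonincreasing functions $w$ with $\|w\|_{p+1}=1$, endowed with the distance of $L^{p+1}$. It is closed, and it is connected, as one sees by normalizing segments. Convolution with $K$ preserves nonnegative radial nonincreasing functions, so $N$ maps $\cC$ continuously into itself.

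Since $pq\ne1$, each fixed point $w\in\cC$ of $N$ has exactly one positive multiple $u$ with $T(u)=u$. By Lemmas \ref{lemsym} and \ref{lemreg}, the map $(u,v)\mapsto u/\|u\|_{p+1}$ is therefore a bijection from the solutions of \eqref{sys} centered at the origin onto the fixed points of $N$ in $\cC$.

\begin{prop}\label{propit}
The map $N$ has exactly one fixed point in $\cC$. For every $w_0\in\cC$, the iterates $w_i=N^i(w_0)$ converge to it in $L^{p+1}$.
\end{prop}

\pf {\sl Step 1. Every orbit accumulates at a fixed point.} For $w\in\cC$, let $z=Kw^p$ and $Q(w)=\|z\|_{q+1}>0$. Using H\"older's inequality twice, we get
\begin{align}\label{Lyap}
Q(w)^{q+1}=\int w^pT(w)\le\|T(w)\|_{p+1}=\int z^qK\big[N(w)^p\big]\le Q(w)^qQ(N(w)).
\end{align}
Hence $Q(N(w))\ge Q(w)$. If equality holds, the first inequality in \eqref{Lyap} is an equality, which means that $N(w)=w$.

Next, $T(\cC)$ is relatively compact in $L^{p+1}$. Indeed, the functions $z^q$ are bounded in $L^s$, where $s=(q+1)/q<p+1$. So the radial nonincreasing functions $T(w)=K(z^q)$ are bounded in $L^s\cap L^{p+1}$. This gives $T(w)\le Cr^{-n/s}$, so that their tails are uniformly small in $L^{p+1}$. Moreover, by Young's inequality,
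$$\|T(w)(\cdot+y)-T(w)\|_{p+1}\le C\|K(\cdot+y)-K\|_{1/(1-\theta)}\to0\quad\mbox{as }y\to0,$$
uniformly in $w\in\cC$. The Kolmogorov-Riesz theorem then applies.

Along an orbit, \eqref{Lyap} gives $\|T(w_i)\|_{p+1}\ge Q(w_0)^{q+1}$. Therefore $(w_i)$ has a limit point $w\in\cC$. As $Q(w_i)$ is monotone and $Q$, $N$ are continuous, we have $Q(N(w))=Q(w)$. So $N(w)=w$.

\smallskip
{\sl Step 2. Every fixed point is attracting.} Let $w=u/\|u\|_{p+1}$ be a fixed point, and let $\cS$ and $\kappa$ be associated with the solution $(u,v)$. We work in the space of radial $L^{p+1}$ functions. By homogeneity, $N'(w)=\Pi T'(u)$, where
$$T'(u)\phi=pq\,u\,\cS^*\cS\Big(\frac\phi u\Big),\qquad\Pi\phi=\phi-\frac{\int u^p\phi}{\int u^{p+1}}\,u.$$
Let $\eta=\Pi\phi/u$. This is the orthogonal projection of $\phi/u$ onto $\cH$, and $\|\eta\|_\mu\le C\|\phi\|_{p+1}$ by H\"older's inequality. Since $\cS^*\cS$ commutes with this projection, for $i\ge1$,
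$$N'(w)^i\phi=(pq)^i\,K(v^q\xi),\qquad\mbox{where }\ \xi=\cS(\cS^*\cS)^{i-1}\eta.$$
As $\nu$ is finite and $s=(q+1)/q\le2$, we have
$$\|K(v^q\xi)\|_{p+1}\le C\|v^q\xi\|_s=C\|\xi\|_{L^s(\nu)}\le C\|\xi\|_\nu\le C\kappa^{2i-1}\|\eta\|_\mu.$$
Thus $\|N'(w)^i\|\le C(pq\kappa^2)^i$, with $C$ independent of $i$. By Proposition \ref{proprad}, this norm is less than $1/2$ for some $i$. Then $N^i$ is a contraction on a small ball centered at $w$. By the continuity of $N$, every orbit entering this ball converges to $w$.

\smallskip
{\sl Step 3. Connectedness.} By the first two steps, every orbit in $\cC$ converges to a fixed point. The basin of attraction of each fixed point is nonempty, and it is open in $\cC$ by Step 2 and the continuity of $N$. These basins form a partition of the connected set $\cC$, so there is exactly one of them. \qed

\subsection{Proof of Theorem \ref{thm1}}
The necessity of \eqref{sub} is contained in Lemma \ref{lemdil}. Under \eqref{sub}, existence and uniqueness up to translations follow from Lemma \ref{lemsym} and Proposition \ref{propit}.

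Let $\phi,\psi\in L^2(\R^n)$ solve \eqref{lin}. Then $\eta=\phi/u$ belongs to $L^2(\mu)$, and inverting $P$ gives
$$\psi=p\,v\,\cS\eta,\qquad\eta=pq\,\cS^*\cS\eta.$$
By \eqref{spec}, $\eta\in Z$. Hence $\phi=e\cdot\nabla u$ for some $e\in\R^n$, and $\psi=e\cdot\nabla v$ by \eqref{trans}. \qed

\subsection{Proof of Corollary \ref{cor1}}
For $p=q$, the condition \eqref{sub} becomes $(n-2m)p<n+2m$. If $(u,v)$ is the solution of \eqref{sys} centered at the origin, then $(v,u)$ is also such a solution, so $u=v$. Conversely, any positive solution $u\in C_0(\R^n)$ of $Pu=u^p$ gives a solution $(u,u)$ of \eqref{sys}. This proves existence and uniqueness. The description of the kernel follows by taking $\psi=\phi$ in \eqref{lin}.

Finally, let $w$ be a real extremal of \eqref{Sob} with $\|w\|_{p+1}=1$, so that $Pw=C_*w^p$. By duality, \eqref{Sob} is equivalent to
$$\int fKf\le C_*^{-1}\|f\|_{(p+1)/p}^2,\quad\forall\;f\in L^{(p+1)/p}(\R^n),$$
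and equality holds for $f=w^p$. If $f$ changed sign, replacing it by $|f|$ would strictly increase the left-hand side, since $K>0$. So $w$ has a constant sign, and a multiple $\tilde u\ge0$ of $w$ satisfies $\tilde u=K(\tilde u^p)$. By Lemma \ref{lemreg} and uniqueness, $\tilde u$ is a translate of $u$. \qed

\end{document}
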